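\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ss}{\mathbb S}
\newcommand{\g}{\mathrm g}
\newcommand{\dd}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm*}{\sc Theorem}
\newtheorem*{maincor*}{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Density of minimal spheres and tori]{Density of minimal spheres and tori in $3$-spheres of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

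\begin{document}

\begin{abstract}
We prove that, for an open and dense set of metrics of positive Ricci curvature on the $3$-sphere, immersed minimal $2$-spheres are dense. So are immersed minimal tori, and closed minimal surfaces of any other fixed topological type. In fact, every minimal disk is a smooth limit of pieces of such surfaces.
\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian $3$-manifold contains infinitely many closed minimal surfaces~\cite{song}. For generic metrics they are dense, by a theorem of Irie, Marques and Neves~\cite{imn}; see \cite{mns} for equidistribution and \cite{planes} for density of tangent planes. These results do not bound the genus. Once the topology is prescribed, min-max and degree theory produce finitely many solutions. For instance, a metric on $\Ss^3$ with $\Ric>0$ has at least four embedded minimal spheres~\cite{wang-zhou} and five embedded minimal tori~\cite{chu-li}; see also \cite{white-tori,li-wang,clw}.

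Infinite families of fixed genus are classically obtained from symmetry or integrability. The round sphere contains infinitely many immersed minimal tori~\cite{otsuki,lawson,hsiang-lawson,hitchin}. Bettiol and Piccione~\cite{bp} proved the same for ellipsoids with a $2$-torus symmetry, with at most one exception, by following branches of circle-invariant tori. They point out the difficulty of drawing global conclusions when the circle action is not available.

In this paper, we show that symmetry is not needed, and that density holds within each topological type. Both facts follow from an approximation theorem. We use the $C^\infty$ topology on metrics, and our immersions have no branch points.

\begin{mainthm*}
There is an open and dense subset $\mathcal U$ of the space of metrics on $\Ss^3$ with $\Ric>0$ that has the following property. Let $\g\in\mathcal U$, let $F$ be a closed connected surface, and let $X\colon F\to\Ss^3$ be an immersion that is $\g$-minimal near a compact set $K\subsetneq F$. Then there are $\g$-minimal immersions $X_n\colon F\to \Ss^3$, each somewhere injective, that converge smoothly to $X$ near $K$.
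\end{mainthm*}

The domain $F$ does not change along the sequence, and it need not be orientable. An immersed closed disk extends to an immersion of any $F$. Hence every minimal disk is a limit of pieces of minimal spheres, and also of minimal tori.

\begin{maincor*}
For $\g\in\mathcal U$ and each closed connected surface $F$, the tangent planes of somewhere injective minimal immersions $F\to(\Ss^3,\g)$ are dense in the Grassmann bundle of $2$-planes. In particular, every nonempty open set meets infinitely many geometrically distinct minimal spheres and minimal tori.
\end{maincor*}

The Theorem cannot hold for all metrics with $\Ric>0$. In the round sphere, every minimal sphere is an equator~\cite{almgren}, and there are no minimal projective planes~\cite{lawson}. Nor can the surfaces be embedded: a bumpy metric with $\Ric>0$ has only finitely many embedded minimal surfaces of each genus, by \cite{choi-schoen}. Runge theorems for noncompact minimal surfaces in $\R^n$ are well developed~\cite{afl}, but rest on the Weierstrass representation, which is not available here.

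The proof trades the mean curvature of $X$ for many small catenoidal necks, each leading to a separate sphere. Attaching spheres does not change the topology. The difficulty is to find spheres in the required positions, since there may be only countably many. We build long periodic chains of minimal spheres, along which further spheres can be attached or omitted. These choices act like the digits of a real number: infinite sequences of them realize an \emph{open} set of tangent planes. Positive Ricci curvature then spreads this flexibility over all of $\Ss^3$.

Several ingredients are borrowed. Necks are described by singular Jacobi fields, as in the linearized doubling of Kapouleas and McGrath~\cite{km}, and the linear analysis on the catenoid follows Mazzeo and Pacard~\cite{mp}. Placing necks on an index one surface by extremizing a Coulomb energy is an idea of Chu and Stern~\cite{chu-stern}, who obtain doublings of large genus. Balancing mean curvature against necks is familiar from constant mean curvature doublings~\cite{butscher-pacard}. The digit mechanism is modeled on the blenders of Bonatti and D\'iaz~\cite{bd}, and the use of tangencies on the work of Newhouse~\cite{newhouse}. Besides standard elliptic theory, we use the following results. Bumpy metrics are dense~\cite{white}. If $\Ric>0$, then $\Ss^3$ contains an embedded minimal sphere of index one~\cite{mn} and at least two embedded minimal spheres~\cite{white}, and any two of these intersect~\cite{frankel}.

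Section~\ref{sec:setup} contains the analysis of a single neck. In Section~\ref{sec:tangencies}, we create tangencies between minimal surfaces by perturbing the metric. Section~\ref{sec:chains} constructs the chains and defines $\mathcal U$. The Theorem and Corollary are proved in Section~\ref{sec:approx}, where the metric is no longer perturbed.

\section{Geometric setup}\label{sec:setup}

\subsection{Graphs}
Surfaces are immersed and connected. If a surface is one-sided, functions and densities on it are twisted by the normal bundle. A \emph{tubular chart} of $X\colon F\to\Ss^3$ is an extension of $X$ to a local diffeomorphism $\Phi(x,z)$, defined for $|z|$ small. Fermi coordinates are the default choice. Define the density $\cH(u)$ by
\[
\tfrac{\dd}{\dd t}\big|_{t=0}\operatorname{Area}\{z=u+t\phi\}=-\int\cH(u)\,\phi,
\qquad H:=\cH(0),\quad L:=D\cH(0).
\]
The graph of $u$ is minimal where $\cH(u)=0$. The operator $L$ is symmetric and elliptic. For a minimal surface in Fermi coordinates it is the Jacobi operator $(\Delta+V)\,\dd A$, where $V=|A|^2+\Ric(\vec n,\vec n)$.

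Fix $\alpha=\frac12$. Unless stated otherwise, $\|\cdot\|$ is the $C^{1,\alpha}$ norm for functions and the $C^{-1,\alpha}$ norm for densities, uniformly local on noncompact surfaces. Here $C^{-1,\alpha}$ consists of sums of $C^{0,\alpha}$ densities and their first derivatives; it contains $L^4$. Since $\cH$ has divergence form, it is smooth between these spaces. We write $j^1u(x)\in\R^3$ for the $1$-jet of $u$ at $x$. A \emph{unit source} at $q$ is a smooth density $e$ such that $e-\delta_q=Lw$ for a distribution $w$ supported in a small disk about $q$. Thus $\int e\phi=\phi(q)$ whenever $L\phi=0$.

We use the Implicit Function Theorem in the following form. Suppose $D\Psi$ stays within $1/(2C)$ of a fixed operator with a right inverse of norm at most $C$, on the ball of radius $2C\|\Psi(x_0)\|$ about $x_0$. Then $\Psi$ has a zero in that ball, which can be chosen to depend differentiably on parameters.

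\begin{lemma}\label{lem:control}
Let $F$ be closed.
\begin{enumerate}[\rm (i)]
\item Let $Z\subset F$ be open and nonempty, and $E\subset F\setminus\overline Z$ be finite. There is a finite-dimensional space $\mathcal A$ of smooth densities supported in $Z$ such that $(u,a)\mapsto(Lu-a,\,j^1u|_E)$, $a\in\mathcal A$, is onto.
\item If $\psi\geq0$ is a nonzero smooth density, then $L-\eps\psi$ is invertible for all small $\eps\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $L$ is Fredholm, it suffices to allow all $a$ supported in $Z$. An element of the cokernel gives a distribution $\phi$ that vanishes on $Z$, with $L\phi$ supported in $E$ and of order at most one. By unique continuation, $\phi$ is supported in $E$. Then $L\phi$ has order at least two unless $\phi=0$.

(ii) Otherwise, normalized elements $\phi_\eps\in\ker(L-\eps\psi)$ subconverge to some nonzero $\phi\in\ker L$. Symmetry gives $\int\psi\phi_\eps\phi=0$, so $\int\psi\phi^2=0$. This contradicts unique continuation.
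\end{proof}

Call an open disk $Z\subset F$ \emph{exposed} if $X|_Z$ is an embedding and $X^{-1}(X(Z))=Z$. Conformal factors $\exp(za+z^2\psi)$, cut off near $X(Z)$, produce any small compactly supported change of mean curvature on $Z$. With $a=0$, they keep a minimal surface minimal, and make it nondegenerate by Lemma~\ref{lem:control} (ii). The same applies to Dirichlet problems.

\begin{remark}\label{rem:local}
In normal coordinates at $x$, rescaled by $1/\lambda$, the metric is $O(\lambda^2)$-close to Euclidean. Lemma~\ref{lem:control} (i) applies to a compact surface with boundary after extending it to a closed one. Hence a compact piece of a catenoid through the origin can be corrected to a small $\g$-minimal surface with the same tangent plane at $x$. Correcting the graph of $\lambda$ times a harmonic quadratic polynomial gives minimal disks tangent to any given plane, with second fundamental form as close as we wish to any trace-free form.
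\end{remark}

\subsection{Catenoidal necks}
Let $D_r\subset\R^2$ be the disk of radius $r$. Fix a large integer $k$ and a small $\delta>0$. A \emph{datum} consists of a metric $\g$ on $D_2\times(-1,1)$ that is $\delta$-close to Euclidean in $C^k$, functions $u^\pm$ on $D_2$ with $\|u^\pm\|<\delta$, and a point $p\in D_\delta$.

Take the minimal graph over $D_2\setminus D_{1/2}$ with the boundary values of $u^\pm$, and let $v^\pm$ be the minimal graph over $D_1$ that agrees with it on $\partial D_1$. Let $\nu^\pm$ be the normal component of $\partial_z$ along $v^\pm$. Let $G^\pm(\cdot,p)$ be the Dirichlet Green's function of the Jacobi operator of $v^\pm$, normalized as $\log\operatorname{dist}(\cdot,p)+R^\pm(p)+o(1)$. Finally, fix a cutoff $\chi$ that vanishes near $\overline{D_{1/4}}$ and equals $1$ outside $D_{1/3}$.

The next result encodes a neck as a pair of sources and three matching conditions.

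\begin{proposition}\label{prop:neck}
For small $\tau\neq0$, there are densities $\sigma^\pm\in C^{0,\alpha}$ supported in $D_{1/2}$, and a vector $J\in\R\times\R^2$, that are $C^1$ functions of $\tau$ and the datum and satisfy:
\begin{enumerate}[\rm (i)]
\item If $\cH(u^\pm)=\sigma^\pm$ and $J=0$, then the graphs of $u^\pm$ over $D_2\setminus D_{1/2}$ are the ends of a minimal annulus. Rescaled by $1/|\tau|$ about its center, which lies over $p$, the annulus approaches a catenoid with axis normal to $v^\pm$ as $\tau\to0$.
\item There are $C^2$ functions $A,B$ of the datum such that
\begin{align*}
\sigma^\pm&=\pm\tau\, D\cH(v^\pm)\big(\chi G^\pm(\cdot,p)/\nu^\pm\big)+O(|\tau|^{4/3}),\\
J&=j^1(v^+-v^-)(p)+A\,\tau\log|\tau|+B\,\tau+O(|\tau|^{4/3}).
\end{align*}
The remainders obey the same bounds after applying $\tau\partial_\tau$ or differentiating in the datum.
\item If $(x,z)$ are Fermi coordinates of a minimal disk and $u^\pm=0$, then $A=(2,0)$ and $B=(2R-2\log2,\,\dd R)(p)$, where $R=R^\pm$.
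\end{enumerate}
\end{proposition}

\begin{proof}
Throughout, $\eps>0$ denotes an arbitrarily small exponent, and estimates include the corresponding scale-invariant bounds on derivatives.

\emph{Matching conditions.} Let $(y,\zeta)$ be Fermi coordinates of $v^\pm$, with $y$ normal coordinates at a point $P^\pm$. Then
\[
G^\pm(y,P^\pm)=\log|y|+R^\pm+b^\pm\cdot y+G_2^\pm(y),\qquad G^\pm_2=O(|y|^{2-\eps}),
\]
where $b^\pm=\frac12\dd R^\pm$ by symmetry of $G^\pm$. Put
\begin{equation}\label{eq:center}
\zeta^\pm=\pm\tau\big(R^\pm+\log(|\tau|/2)\big),
\end{equation}
and choose $P^\pm$ so that the point $c^\pm=(0,\zeta^\pm)$ lies over $p$. Let $\Pi^\pm$ be the tangent plane at $c^\pm$ of $\{\zeta=\zeta^\pm\pm\tau b^\pm\cdot y\}$. In the coordinates $(x,z)$, the planes $\Pi^\pm$ are $1$-jets at $p$; let $J$ be their difference. It is a regular function of the datum, $\tau$ and $\tau\log|\tau|$. Taylor's formula gives its expansion, as well as (iii).

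\emph{Approximate solution.} Consider the catenoid $(t,\theta)\mapsto(re^{i\theta},\tau t)$, where $r=|\tau|\cosh t\leq1$. Place the part $\pm t\geq-1$ in the Fermi chart of $v^\pm$, tilt it so that its waist is parallel to $\Pi^\pm$, center it at $c^\pm$, and add $\pm\tau G_2^\pm$ to its height. For $r\geq2|\tau|$, the result is the graph of a function $f=\pm\tau G^\pm+O(|\tau|^{3-\eps}r^{-2})$. We claim that its mean curvature $\mathsf H$, and the odd part of $\mathsf H$ under $\theta\mapsto\theta+\pi$, satisfy
\begin{equation}\label{eq:error}
r^2\,\mathsf H=O(|\tau|^{2-\eps}),\qquad r^2\,\mathsf H^{\rm odd}=O(|\tau|^{2-\eps}r).
\end{equation}

For $r\geq2|\tau|$, write $\mathsf H=M_0(f)+(\mathcal J-\Delta_0)f+Q(f)$. Here $M_0$ and $\Delta_0$ are the Euclidean mean curvature and Laplacian, and $\mathcal J$ is the Jacobi operator. The tilted catenoid solves $M_0=0$, and $\mathcal JG^\pm=0$, so the first two terms add up to $O(|\tau|^{3-\eps}r^{-2})$. Moreover,
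\[
|Q(f)|\leq C\big(|f||\nabla^2f|+|\nabla f|^2+f^2+r^2|\nabla f|^2|\nabla^2f|\big)\leq C|\tau|^{2-\eps}r^{-2}.
\]
The metric is $\dd\zeta^2+|\dd y|^2+\zeta\,q(\dd y,\dd y)+O(|y|^2+\zeta^2)$, with $q$ constant. Dropping its last term, the tilt and $G_2^\pm$ changes $Q(f)$ by $O(|\tau|^{2-\eps}r^{-1})$, and what remains is even. For $r\leq2|\tau|$, the same simplifications change $\mathsf H$ by $O(|\tau|^{1-\eps})$ and leave an even term of size $O(|\tau|^{-\eps})$. This proves \eqref{eq:error}.

On $|t|\leq1$, express each half in ambient normal coordinates at $c^\pm$, with horizontal plane $\Pi^\pm$ and first axis along the projection of $\partial_{x_1}$. Each half then differs from the model catenoid by $O(|\tau|^{2-\eps})$, and is equivariant under the half-turn up to $O(|\tau|^{3-\eps})$. Both metrics are Euclidean up to $O(\tau^2)$. Interpolate between the two parametrizations, and between the two metrics, with a cutoff in $t$. If $J=0$, the two charts coincide and we obtain an actual surface.

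On $\frac18\leq r\leq\frac14$, interpolate to the vertical graph of $v^\pm\pm\tau G^\pm/\nu^\pm$, parametrized by $x=re^{i\theta}$. This moves the surface by $O(|\tau|^{2-\eps})$. Both modifications preserve \eqref{eq:error}.

\emph{Correction.} Displace the surface by $w$ times a unit vector field that is normal for $r\leq\frac18$ and vertical for $r\geq\frac14$. Multiplied by $r^2$, the minimal surface equation reads
\[
r^2\,\mathsf H+L_0w+L_1w+O(|w|^2_{C^{2,\alpha}}/r)=0,\qquad L_0=\partial_t^2+\partial_\theta^2+2\operatorname{sech}^2t,
\]
where $L_1$ has coefficients $O(\delta r+|\tau|^{1-\eps})$. We use the norm
\[
\|w\|_*=\|r^{-1/2}w\|_{C^{2,\alpha}}+\|r^{-5/4}w^{\rm odd}\|_{C^{2,\alpha}},
\]
and its $C^{0,\alpha}$ analogue on the target.

In these norms, $L_0$ has a right inverse bounded independently of $\tau$. For the Fourier modes $0$ and $\pm1$, integrate from $t=0$; the homogeneous solutions grow at most like $|t|$ and $e^{|t|}$, respectively. For the other modes, solve the Dirichlet problem $L_0w=f$. Then $n(t)=\|w(t,\cdot)\|_{L^2}$ satisfies $n''\geq2n-\|f(t,\cdot)\|_{L^2}$, so $\cosh^{1/2}t$ and $\cosh^{5/4}t$ are barriers.

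By \eqref{eq:error}, $r^2\,\mathsf H$ has norm $O(|\tau|^{3/2-\eps})$. The operator $L_1$ has norm $O(\delta+|\tau|^{1/4-\eps})$, and the quadratic term has norm $O(|\tau|^{-5/4}\|w\|_*^2)$. The contraction principle gives a solution with $\|w\|_*\leq|\tau|^{7/5}$.

Identify the cylinders for nearby $\tau$ by a rotationally symmetric stretch in the region where $r$ is of order one. Applying $\tau\partial_\tau$, or differentiating in the datum, then preserves \eqref{eq:error} and the quadratic estimate, and leaves $L_1$ bounded. So these derivatives of $w$ are also $O(|\tau|^{7/5})$.

The construction only requires $C^{2,\alpha}$ boundary values for $v^\pm$, and it alters them by a map that is $O(|\tau|^{7/5})$-close to the identity in $C^1$. Precomposing with the inverse of this map restores the given boundary values, and only affects the remainders. The ends are now graphs of $v^\pm+W^\pm$ over $D_1\setminus D_{1/4}$. Set $\sigma^\pm=\cH(v^\pm+\chi W^\pm)$. Then (ii) holds, and (i) follows from uniqueness of small solutions to the Dirichlet problem.
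\end{proof}

\subsection{Gluing at a tangency}
A tangency between minimal surfaces is \emph{simple} if their second fundamental forms differ there. Near such a point, write both as graphs over a small disk in the Fermi chart of the first, and rescale. For nearby $(\g,u^+,u^-)$, the function $v^+-v^-$ has a nondegenerate critical point. Its critical value $h$ is called the \emph{gap}. We always choose a tubular chart of the second surface with the same vertical lines near the tangency, up to translation in $z$.

\begin{proposition}\label{prop:tangent}
Near a simple tangency, there are $C^1$ maps $\sigma^\pm(\g,u^+,u^-)$ with the following properties. If $h=0$, they vanish. If $h\neq0$ and $\cH(u^\pm)=\sigma^\pm$, the graphs are joined by a neck, and every Jacobi field on the resulting annulus agrees on its ends with a solution of the linearized equations. As $(\g,u^+,u^-)$ tends to the tangent configuration,
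\begin{equation}\label{eq:tangent}
D\sigma^\pm=o(1),\qquad \sigma^\pm=\pm\frac{\pi h}{\log(1/|h|)}\big(e^\pm+o(1)\big),
\end{equation}
where $e^\pm$ are fixed unit sources at the point of tangency.
\end{proposition}

\begin{proof}
The last two components of $J=0$ determine $p$, within $O(|\tau\log|\tau||)$ of the critical point. The first becomes $h+(2+o(1))\tau\log|\tau|=0$, and its $\tau$-derivative is $(2+o(1))\log|\tau|$. Thus it determines $\tau$, and $D\tau=O(1/|\log|\tau||)$. This gives \eqref{eq:tangent}, and the sources extend by zero across $h=0$ as $C^1$ maps.

If $h\neq0$, varying the boundary values on $\partial D_1$ produces Jacobi fields with a dense set of boundary values. So the Dirichlet problem on the annulus is nondegenerate, and every Jacobi field arises from such a variation.
\end{proof}

\section{Creating tangencies}\label{sec:tangencies}

In this section, $\Ric>0$ and $S$ is a nondegenerate embedded minimal sphere of index one, with a chosen positive side. We attach $N$ copies of $S$ to one further copy, each by a single neck. The result is a sphere whose necks can be made tangent to surfaces that cross $S$.

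\subsection{Balanced configurations}
Let $L\cG(\cdot,p)=2\pi\delta_p$ on $S$, and write $\cG(x,p)=\log\operatorname{dist}(x,p)+R(p)+o(1)$.

\begin{lemma}\label{lem:balanced}
For large $N$, there are points $p_1,\dots,p_N\in S$ and numbers $\tau_i>0$ such that
\begin{equation}\label{eq:balanced}
j^1\Big(\sum_{j\neq i}\tau_j\cG(\cdot,p_j)\Big)(p_i)+\tau_i\big(2R+2\log(\tau_i/2),\,\dd R\big)(p_i)=0\quad\text{for all }i.
\end{equation}
The $\tau_i$ have bounded ratios and lie in $[e^{-CN},e^{-cN}]$. The points are $cN^{-1/2}$-separated, and become dense in $S$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Since $V>0$, the probability measure $\mu_0$ proportional to $V\dd A$ has full support, and its potential $\int\cG(\cdot,p)\,\dd\mu_0(p)$ is a constant $m_0>0$. Maximize the upper semicontinuous function
\[
\sum_{i\neq j}t_it_j\,\cG(p_i,p_j)+2\sum_it_i^2\big(R(p_i)+\log t_i\big)
\]
over $p_i\in S$ and $t_i\geq0$ with $\sum t_i^2=1$, where $0\cdot(-\infty)=0$. Let $\Lambda$ be the maximum. Averaging over independent $\mu_0$-distributed points with equal weights gives $\Lambda\geq(m_0-o(1))N$. Also $\Lambda\leq CN$, since $\cG$ is bounded above.

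Put $U_i=\sum_{j\neq i}t_j\cG(\cdot,p_j)$. If $t_i=0$, we could move $p_i$ to a point where $U_i>0$ and increase $t_i$, gaining to first order. So all $t_i$ are positive, the points are distinct, and
\begin{equation}\label{eq:lagrange}
U_i(p_i)+2t_i\big(R(p_i)+\log t_i\big)=\Lambda t_i,\qquad \dd(U_i+t_iR)(p_i)=0.
\end{equation}
Thus $\tau_i=2e^{-\Lambda/2}t_i$ solves \eqref{eq:balanced}.

From $U_i\leq C\sqrt N$ and \eqref{eq:lagrange} we get $t_i\leq CN^{-1/2}$, hence $\sum t_j\geq c\sqrt N$. The point $p_i$ maximizes $U_i+t_iR$, so comparison with the $\mu_0$-average gives $U_i(p_i)\geq c\sqrt N$. Then \eqref{eq:lagrange} yields $t_i\geq cN^{-1/2}$. For each $j\neq i$ we have
\[
\Delta(U_i+t_iR)\geq2\pi t_j\delta_{p_j}-C\sqrt N.
\]
The mean value formula on an isothermal disk of radius $N^{-1/2}$ about the maximum point $p_i$ gives $t_j\log\big(N^{-1/2}/\operatorname{dist}(p_i,p_j)\big)\leq CN^{-1/2}$. This is the separation.

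Finally, let $\mu$ be a weak limit of $\sum t_i\delta_{p_i}/\sum t_i$. Truncating $\cG$ from below and using $(\sum t_i)^2\leq N$, we find $\iint\cG\,\dd\mu\,\dd\mu\geq m_0$. Hence the potential $f$ of $\mu-\mu_0$ lies in $H^1$, and the form $Q(f,f)=\int fLf$ satisfies $Q(f,f)\geq0$, $Q(f,1)=0$ and $Q(1,1)>0$. As $S$ is nondegenerate of index one, $f=0$. So $\mu=\mu_0$, and the points become dense.
\end{proof}

\begin{proposition}\label{prop:star}
There are metrics $\g_N\to\g$, for which $S$ is still minimal, and nondegenerate $\g_N$-minimal spheres $S_N$ that converge to $S$ in Hausdorff distance. Each point of $S$ is a limit of centers of necks of $S_N$. These necks rescale to catenoids with axis normal to $S$, and any fixed compact part of the rescaled neck eventually lies on the positive side of $S$.
\end{proposition}

\begin{proof}
Write $\g=\dd z^2+\gamma_z$ near $S$. For a function $\omega$ on $S$, consider the metric
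\[
\g_\omega=\dd z^2+\exp\big(2\omega+\tfrac12V(1-e^{-2\omega})z^2\big)\gamma_z,
\]
with the exponent cut off in a thin fixed neighborhood of $S$. Then $S$ is minimal, with the same conformal structure and the same density $V\dd A$. Thus $L$ and $\cG$ are unchanged, while $R$ becomes $R-\omega$.

Take $p_i,\tau_i$ from Lemma~\ref{lem:balanced}. Put $\tau=\max\tau_i$, and write $\widetilde O$ for bounds up to a power of $N$. Let $D_i$ be the disk of radius $N^{-2}$ about $p_i$. Let $\omega$ equal an affine function $\ell_i$ on each $D_i$, cut off at twice the radius, with coefficients at most $\tau^{1/4}$. Then $\g_\omega\to\g$ smoothly.

Let $\sigma_i^\pm$ and $J_i$ be given by Proposition~\ref{prop:neck}, rescaled to $D_i$, for the point $p_i$, the size $\tau_i$ and a pair of functions $(u,u_i)$. The system
\[
\cH(u)=\textstyle\sum_i\sigma_i^+,\qquad\cH(u_i)=\sigma_i^-\quad(1\leq i\leq N)
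\]
on $N+1$ copies of $S$ has right-hand sides of $C^1$ norm $\widetilde O(\tau)$. So it has a unique small solution, continuous in $(\ell_i)$. Away from the sources,
\[
u=\textstyle\sum_j\tau_j\cG(\cdot,p_j)+\widetilde O(\tau^{4/3}),\qquad u_i=-\tau_i\cG(\cdot,p_i)+\widetilde O(\tau^{4/3}).
\]
Up to the same error, the disks $v^\pm$ over $D_i$ are obtained from these expressions by subtracting $\pm\tau_i$ times the Dirichlet Green's function of $D_i$. Its regular part cancels against the term $B$ in $J_i$. By \eqref{eq:balanced}, what remains is
\[
J_i/\tau_i=-\big(2\ell_i(p_i),\,\dd\ell_i\big)+\widetilde O(\tau^{1/3}).
\]
Brouwer's theorem provides $(\ell_i)$ with all $J_i=0$. This yields a minimal sphere $S_N$.

By \eqref{eq:center}, the necks are centered at heights at least $cN\tau$, which is much larger than their size. Likewise, over $\partial D_i$ we have $u\geq cN\tau$, while all $|u_j|\leq C\tau\log N$. So $S_N$ has an exposed disk disjoint from $S$, and an arbitrarily small perturbation there makes it nondegenerate.
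\end{proof}

\subsection{Prescribing tangencies}
A nondegenerate closed minimal surface persists under small changes of the metric. We keep the same name for its continuation.

\begin{proposition}\label{prop:create}
Let $\Sigma$ be a nondegenerate closed minimal surface with an exposed disk disjoint from $S$. Suppose it crosses $S$ transversely at distinct points $q_1,\dots,q_m$. After an arbitrarily small change of metric that keeps $S$ minimal, there is a nondegenerate minimal sphere, arbitrarily close to $S$, having simple tangencies with $\Sigma$ at points arbitrarily close to the $q_j$ and on the positive side of $S$. Any sufficiently small gaps can then be produced by a further change of metric, which tends to zero with them.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:control} (i), there is a family of conformal changes supported near the exposed disk, with parameter $b\in\R^m$, for which the signed distances from the $q_j$ to $\Sigma$ are local coordinates at $b=0$. Apply these changes to $\g_N$. They do not affect $S$ or $S_N$.

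Choose a neck of $S_N$ converging to each $q_j$. After rescaling, the signed distance to $\Sigma$, minus a constant, converges to a linear function whose gradient is not along the axis. Such a function has a nondegenerate critical point on the catenoid. So the signed distance has a nondegenerate critical point on the neck. As $N\to\infty$, the $m$ critical values converge in $C^1$, as functions of $b$, to the coordinates above. Hence they vanish at some $b_N\to0$ and are local coordinates there. The same is then true of the gaps.
\end{proof}

\section{Chains of minimal spheres}\label{sec:chains}

Starting from any metric with $\Ric>0$, we now make finitely many arbitrarily small perturbations to arrive at an open set of metrics for which the Theorem will hold.

\subsection{A periodic minimal cylinder}
First make the metric bumpy. Let $S$ be an embedded minimal sphere of index one, and $S'$ another embedded minimal sphere. By Lemma~\ref{lem:control} (i) and Sard's theorem, a perturbation away from $S$ makes them transverse. They intersect, so $S'\setminus S$ has a component $\Omega$ on the negative side of $S$. A further perturbation makes its Dirichlet problem nondegenerate. All surfaces in this section will lie in a thin neighborhood $\mathcal N$ of $S\cup S'$, with $\overline{\mathcal N}\neq\Ss^3$.

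Apply Proposition~\ref{prop:create} to $S'$ with $m=2$, obtaining a sphere $S^*$. Open both gaps to the same small value $h>0$. Given an interval $I\subset\Z$, take a copy of $S'$ for each even $i\in I$ and a copy of $S^*$ for each odd $i\in I$. Couple the copies $i$ and $i+1$ by the sources of Proposition~\ref{prop:tangent}, at the first tangency if $i$ is even and at the second if $i$ is odd.

By \eqref{eq:tangent}, this is a contraction problem in $\ell^\infty(I;C^{1,\alpha})$, uniformly in $I$. Its unique small solution has norm $o(h)$, so all gaps remain comparable to $h$. We call the resulting minimal surface a \emph{chain}. Chains have uniformly bounded geometry. By uniqueness, the chain $Y$ with $I=\Z$ is periodic. It is a cylinder covering a minimal torus or Klein bottle $T$. The chains $\Sigma_n$ with $I=[-n,n]$ are spheres, and converge locally to $Y$.

The linearized system has no nonzero bounded solution. By Proposition~\ref{prop:tangent}, no chain has a nonzero bounded Jacobi field. It follows that
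\begin{equation}\label{eq:C1}
\|L^{-1}\|\leq C_1\quad\text{on all chains}.
\end{equation}
Indeed, if $\|u_n\|=1$ and $\|Lu_n\|\to0$, Schauder estimates give points where $|u_n|\geq c$. A limit based at these points is a chain with a nonzero bounded Jacobi field. Surjectivity follows for finite chains from the Fredholm alternative, and for infinite ones by taking limits. We refer to this reasoning as the \emph{limit argument}.

The tangencies are disjoint from $\overline\Omega$. So, for small $h$, the surface $T$ contains a Dirichlet-nondegenerate domain, again denoted $\Omega$, along whose boundary it crosses $S$ transversely. Fix a lift of $\Omega$ to $Y$. By unique continuation,
\begin{equation}\label{eq:unique}
\text{a Jacobi field on $Y$ that vanishes on $\partial\Omega$ is zero.}
\end{equation}

\subsection{Linear theory}
Identify $Y$ conformally with $\R\times(\R/2\pi\Z)$, with coordinates $(t,\theta)$. Let $\Theta$ be an orientation-preserving deck transformation that shifts $t$ by $\ell>0$. Write $f^{(n)}$ for the translate of $f$ by $\Theta^n$. For $\gamma>0$, put
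\[
w_n(t)=\exp\big(\gamma\min\{\max\{t,0\},\,n\ell\}\big).
\]

\begin{lemma}\label{lem:linear}
There are $\gamma,n_0,C_0>0$, a point $x_*\in\{t<0\}$, and unit sources $e=(e_1,\dots,e_m)$ at points $q_j\in\partial\Omega$, such that for all $n\geq n_0$ the operator
\[
(u,b)\longmapsto\big(Lu-b\cdot e^{(n)},\ j^1u(x_*)\big),\qquad b\in\R^m,
\]
has a right inverse of norm at most $C_0$. Here functions and densities are measured relative to the weight $w_n$, and $b$ has norm $e^{-\gamma n\ell}|b|$.
\end{lemma}

\begin{proof}
We have $L=\partial_t^2+\partial_\theta^2+W$ with $W$ bounded. Let $\gamma$ be a large half-integer. Invert the flat Laplacian on the $j$th Fourier mode by convolution with $-e^{-|jt|}/(2|j|)$ if $|j|>\gamma$, and with $1_{t>0}\sinh(jt)/j$ if $|j|<\gamma$. After multiplication by $e^{-\gamma t}$, these kernels are bounded by $Ce^{-|t|/2}/\gamma$. Hence $L$ has an inverse $L_\gamma^{-1}$ on $e^{\gamma t}L^\infty(\R;L^2)$ of norm at most $C/\gamma$. By local elliptic theory, it is also invertible in the H\"older spaces with this weight.

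For a large integer $j$, let $f=e^{jt}\cos j\theta$. The Jacobi field
\[
f-L^{-1}_{j+1/2}(1_{t>0}Wf)-L^{-1}_{j-1/2}(1_{t<0}Wf)
\]
is bounded for $t\leq0$, grows at most like $e^{(j+1/2)t}$, and is $O(1/j)$-close to $f$ in $L^2(\{t=0\})$. Three values of $j$ give linearly independent fields $\phi_1,\phi_2,\phi_3$.

Their $1$-jets are independent at some $x_*\in\{t<0\}$. Otherwise, on some open set, $\phi_3/\phi_1=\varphi(\phi_2/\phi_1)$ for a function $\varphi$, with $\dd(\phi_2/\phi_1)\neq0$. Both quotients solve $\operatorname{div}(\phi_1^2\nabla\,\cdot)=0$, so $\varphi$ is affine. By unique continuation, this contradicts linear independence. Now fix a half-integer $\gamma$ larger than the three growth rates.

Consider $L$ with the weight $e^{\gamma\min\{t,0\}}$. Patching $L_\gamma^{-1}$ on the left with the inverse \eqref{eq:C1} on the right gives a right parametrix whose error is compact and has compact support. So the range is closed and has finite codimension. A functional annihilating it is determined by its restriction to compactly supported densities, which is a Jacobi field. By \eqref{eq:unique}, finitely many unit sources $e_j$ at points of $\partial\Omega$ span the cokernel.

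Now split a given density into parts supported in $\{t\leq1\}$ and $\{t\geq0\}$. Use \eqref{eq:C1} for the first, and the previous paragraph translated by $\Theta^n$ for the second. This gives a right inverse of $(u,b)\mapsto Lu-b\cdot e^{(n)}$, bounded independently of $n$.

To prescribe the $1$-jet, cut off a combination of the $\phi_i$ near $t=n\ell$. Its weighted norm is bounded. The error produced by the cutoff has weighted norm $o(1)$ as $n\to\infty$, and removing it changes the $1$-jet by $o(1)$.
\end{proof}

We may take $n_0$ so large that the sources $e^{(n)}$, $n\geq n_0$, are supported in $\{t>0\}$. After doubling $C_0$ and $C_1$, both \eqref{eq:C1} and Lemma~\ref{lem:linear} persist under small changes of the metric and of $x_*$.

\subsection{Switches}\label{subsec:switches}
A \emph{control} is a sequence $c=(c_n)_{n\geq n_0}$ in $[-1,1]^m$. Fix $M\geq1$ with $C_1\|\sum_nc_n\cdot e^{(n)}\|\leq M/4$ for all controls. Next fix a large integer $\kappa$ and a small $\eta>0$, depending only on the constants chosen so far. A control is \emph{discrete} if all its entries lie in $\kappa^{-1}\Z$.

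Replace each $q_j$ by a tight cluster of $2\kappa$ distinct points of $\partial\Omega$. Apply Proposition~\ref{prop:create} to $T$ at these points. We obtain a sphere $S^{**}$ and $2\kappa m$ simple tangencies, which we call \emph{switches}. For small $s>0$, to be chosen last, open their gaps to
\[
\pm\,\frac{s\log(1/s)}{\pi\kappa},
\]
with $\kappa$ gaps of each sign in each cluster.

To turn on a lift of a switch to $Y$, attach a new copy of $S^{**}$ there. Solving the nondegenerate equation on that copy leaves a source on $Y$, which depends on the graph function $u$ near the switch. For $\|u\|=O(s)$, the gap changes only by a factor $1+o(1)$ as $s\to0$. By \eqref{eq:tangent}, the source is $\pm(s/\kappa)(e'+o(1))$ for a unit source $e'$, and its derivative in $u$ is $o(1)$. Comparing cut-off fundamental solutions, we can write $e'=e_j+Lz+r$, with $z$ supported near $q_j$. Here $r$ is as small as we wish if the cluster is tight and the change of metric is small. The function $z$ may be large, but does not depend on $s$.

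For $b\in\kappa^{-1}\Z\cap[-1,1]$, let $P_j(b,u)$ be the sum of the sources of the first $\kappa|b|$ switches of the $j$th cluster that have the sign of $b$. Extend $P_j$ to $b\in[-1,1]$ by Lagrange interpolation. This reproduces linear functions of $b$. So, for $b\in[-1,1]^m$,
\[
P(b,u):=\textstyle\sum_jP_j(b_j,u)=s\big(b\cdot e+Lz(b)+r(b)+o(1)\big),
\]
where $z$ and $r$ are polynomials vanishing at $0$, and $r$ is small. The expansion holds in $C^1$ with respect to $b$, and $D_uP=o(1)$. Define
\[
\cE(c,y)=\cH(u)-\sum_nP(c_n,u\circ\Theta^n)^{(n)},\quad\text{where }u=y+s\sum_nz(c_n)^{(n)}.
\]
With tight clusters and small $s$, we have on the ball $\|y\|\leq Ms$ that
\begin{equation}\label{eq:model}
\cE(c,y)=Ly-s\sum_nc_n\cdot e^{(n)}+\mathcal R(c,y),\quad\ \mathcal R(0,0)=0,\quad\ \|D_{(sc,y)}\mathcal R\|\leq\eta.
\end{equation}
The value of $\mathcal R$ at a point depends only on variables within a fixed distance of it. So the last estimate holds, with $C\eta$ in place of $\eta$, for all the weights $w_n$.

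If $c$ is discrete and $\cE(c,y)=0$, we obtain a minimal cylinder, namely $Y$ with spheres attached. It has no nonzero bounded Jacobi field, by \eqref{eq:C1}, \eqref{eq:model} and Proposition~\ref{prop:tangent}. The same holds for any chain with switches turned on in this way.

We now fix $s$ so that these estimates hold with room to spare. They involve finitely many nondegenerate surfaces and nonzero gaps, so they hold on an open set of metrics. \emph{We define $\mathcal U$ as the union of all open sets of metrics with $\Ric>0$ obtained in this way.} It is open and dense. From now on, $\g\in\mathcal U$ is fixed.

\subsection{Realizing an open set of jets}
The next result is the heart of the proof. It says that discrete controls can solve equations that would seem to need continuous parameters, for any number of weakly coupled cylinders. Products carry the maximum norm.

\begin{proposition}\label{prop:digits}
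There are a disk $D_*\subset\{t<0\}$ about $x_*$ and $\eps_*>0$ such that the following holds for every $N$. Let $x_1,\dots,x_N\in D_*$. Let $f_i(y)$ be densities supported in $D_*$, and $\lambda_i(y)\in\R^3$, depending on the restrictions to $D_*$ of $y=(y_1,\dots,y_N)$, where $\|y_i\|\leq Ms$. Suppose these maps have $C^1$ norm at most $\eps_*$. Then there are discrete controls $c^i$ and functions $y_i$ with
\begin{equation}\label{eq:digits}
\cE(c^i,y_i)=f_i(y),\qquad j^1y_i(x_i)=\lambda_i(y)\qquad(1\leq i\leq N).
\end{equation}
\end{proposition}

\begin{proof}
If $\eta$ and $\eps_*/s$ are small, \eqref{eq:C1} and \eqref{eq:model} show that any solution in the ball satisfies $\|y_i\|\leq Ms/2$.

For $n\geq n_0$, regard \eqref{eq:digits} as a system in the unknowns $(y_i,sc^i_n)_i$, with the other entries of the controls fixed. Use the norms of Lemma~\ref{lem:linear}. The coupling takes place in $D_*$, where $w_n=1$. So, if $\eta$, $\eps_*$ and $D_*$ are small, the derivative of the system is within $1/(2C_0)$ of the direct sum of $N$ copies of the operator in that lemma. This holds uniformly in $n$ and $N$.

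We claim that, for each $n\geq n_0$, there is a solution whose entries lie in $\kappa^{-1}\Z$ at levels below $n$, and vanish at levels above $n$. For $n=n_0$, apply the Implicit Function Theorem at $(0,0)$, taking $\eps_*$ much smaller than $se^{-\gamma n_0\ell}/C_0$.

Given the solution for $n$, round every $c^i_n$ to a nearest point of $\kappa^{-1}\Z^m$. This creates an error of size $Cs/\kappa$ supported near $t=n\ell$. Its norm for the weight $w_{n+1}$ is at most $Cse^{-\gamma n\ell}/\kappa$. Remove it using the unknowns $(y_i,sc^i_{n+1})_i$. The correction has weighted norm at most $Cse^{-\gamma n\ell}/\kappa$. Hence $y_i$ changes by at most $Cs/\kappa$ in the unweighted norm, and $|c^i_{n+1}|\leq C/\kappa$. Here $C$ is independent of $n$, $N$, $\kappa$ and $s$. For large $\kappa$, the correction therefore stays in the domain of the system. This proves the claim.

Each entry of the controls is eventually constant, and the $y_i$ converge geometrically on compact sets. The limit solves \eqref{eq:digits} with discrete controls.
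\end{proof}

\begin{remark}\label{rem:truncate}
These cylinders are limits of spheres. Suppose $\cE(c,y)=f$, with $c$ discrete and $f$ as above. Modify $\Sigma_n$ by $o(1)$ so that it coincides with $Y$ on $\{|t|\leq R_n\}$, where $R_n\to\infty$ slowly. Keep only the entries of $c$ whose sources lie in this region. By \eqref{eq:C1} and \eqref{eq:model}, the equation $\cE=f$ on this sphere has a unique solution in the ball. By uniqueness on $Y$, these solutions converge locally to $y$.

The corresponding spheres have uniformly bounded geometry away from $D_*$. Their limits based at points diverging from $D_*$ are chains with switches, and have no nonzero bounded Jacobi fields. If $f=0$, the spheres are minimal, and their Jacobi operators are uniformly invertible by the limit argument.
\end{remark}

Let $\cO_0$ be the set of tangent planes to graphs over $D_*$ at points where the $1$-jet has norm less than $\eps_*/2$. It is an open subset of the Grassmann bundle of $\Ss^3$.

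\section{Approximation by closed minimal surfaces}\label{sec:approx}

\subsection{Replacing mean curvature by necks}
Let $X\colon F\to\Ss^3$ be a closed surface with a tubular chart. Suppose $H=H_0+H_1$, where the summands have disjoint supports, and that $\partial_z$ is close to the unit normal along $\supp H_0$, to within a small fraction of $\delta$. Let $\beta$ be a smooth function, $E\subset F$ a finite set, and $\mathcal A$ a finite-dimensional space of smooth densities supported away from $\supp H_0$. Assume that
\begin{equation}\label{eq:onto}
(u,a)\longmapsto\big(Lu-\beta H_0u-a,\ j^1u|_E\big),\quad a\in\mathcal A,\quad\text{is onto}.
\end{equation}

\begin{proposition}\label{prop:many}
For small $d>0$, there are disjoint disks $D_i\subset F$ of radius $2d$, centered at points $p_i\in\supp H_0$, and maps $u(y)$, $a(y)$, $f_i(y)$, $\lambda_i(y)$, defined for $y=(y_i)$ in any fixed ball of $\prod_iC^{1,\alpha}(D_i)$, with the following properties. They tend to zero in $C^1$ as $d\to0$, uniformly in $i$. The density $f_i$ is supported in $D_i$, and $j^1u|_E=0$. If
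\[
\cH(y_i)=f_i(y),\qquad j^1y_i(p_i)=\lambda_i(y)\qquad\text{for all }i,
\]
then the graph of $u$ is joined to the graph of each $y_i$ by a minimal neck over $D_i$, and $\cH(u)=H_1+a$ outside the necks.
\end{proposition}

\begin{proof}
Choose a maximal $5d$-separated set $\{p_i\}\subset\supp H_0$, with Voronoi cells $Q_i\subset\supp H_0$. For $u$ in a small fixed ball, put
\[
m_i(u)=e^{(\beta u)(p_i)}\int_{Q_i}H_0=O(d^2).
\]
No neck is placed at $p_i$ if this integral vanishes, and we then set $\sigma_i^\pm=0$.

At the other points, rescale the chart by $1/d$ about $(p_i,u(p_i))$. Let $\bar u$ be the rescaling of $u$. Let $\psi_i$ be the rescaling of $y_i-u$ minus its $1$-jet at $p_i$. Then $\psi_i$ is linear in $y_i-u$, with operator norm $O(d^\alpha)$. Apply Proposition~\ref{prop:neck} with
\[
p=0,\qquad u^+=\bar u,\qquad u^-=\bar u+\psi_i+\ell_i,
\]
where $\ell_i$ is affine. Determine $\ell_i$ and $\tau_i$ by requiring that $J=0$, and that the upper source have integral $m_i(u)$ in the original scale.

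In the rescaled chart, $\int\sigma^+/\tau$ is close to $2\pi$, and the derivative of $J$ in $\ell_i$ is close to minus the identity. So these equations are uniformly solvable for $(\ell_i,\log|\tau_i|)$, with $\tau_i=O(d)$ and with bounded derivatives. The term $j^1(v^+-v^-)$ vanishes identically when $\psi_i=\ell_i=0$. Hence $\ell_i=O(d^\alpha)$ in $C^1$, as a function of $(u,y_i)$.

Return to the original scale. The sources $\sigma_i^\pm$ and their derivatives in $(u,y_i)$ are bounded in $L^\infty$. In particular, $f_i:=\sigma_i^-$ tends to zero in $C^1$ as a map into $L^4$. The density $\sigma_i^+-e^{(\beta u)(p_i)}1_{Q_i}H_0$ is bounded, has integral zero, and is supported in a disk of radius $Cd$. It is therefore the divergence of a vector field supported in that disk, with $C^{0,\alpha}$ norm $O(d^{1-\alpha})$. The same holds for its derivatives in $(u,y_i)$. These disks have bounded overlap, so
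\[
\textstyle\sum_i\sigma_i^+-e^{\beta u}H_0\longrightarrow0\quad\text{in $C^1$, as a map into }C^{-1,\alpha}.
\]
By \eqref{eq:onto}, we can solve $\cH(u)=H_1+a+\sum_i\sigma_i^+$ with $j^1u|_E=0$, and $(u,a)\to0$ in $C^1$ as a function of $y$.

Finally, the lower graph used above is that of $y_i$ exactly when $j^1y_i(p_i)$ equals $\lambda_i:=j^1(u+\ell_i)(p_i)$, with $\ell_i$ in the original scale. Proposition~\ref{prop:neck} (i) concludes the proof.
\end{proof}

\subsection{Global behavior}
Call a closed surface \emph{admissible} if at least one of its tangent planes lies in $\cO_0$, and its tangent planes along $\supp H$ all do. A \emph{free disk} on a surface is a closed disk, disjoint from $\supp H$, with tangent planes in $\cO_0$. Every admissible surface has one. Indeed, the set of points with tangent plane in $\cO_0$ is open and nonempty, and it is not the whole surface because it immerses into $D_*$. So it is not equal to the closed set $\supp H$.

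Let $\cO$ be the set of tangent planes of admissible spheres at points outside $\supp H$. It is open, by Lemma~\ref{lem:control} (i) applied with $Z$ in a free disk.

\begin{lemma}\label{lem:transfer}
Let $X\colon F\to\Ss^3$ be closed, with $H=H_0+H_1$ and the summands disjointly supported. Suppose its tangent planes lie in $\cO$ along $\supp H_0$, and in $\cO_0$ along $\supp H_1$. Let $K$ be a compact set disjoint from $\supp H$ and from some free disk, and let $x\in K$. Then $X$ is a smooth limit, near $K$, of admissible immersions of $F$. These are minimal near $K$, have the same tangent plane at $x$, and have a free disk disjoint from $K$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:many} in Fermi coordinates, with $\beta=0$, $E=\{x\}$, and $\mathcal A$ supported in part of the free disk.

For each $p\in\supp H_0$, choose an admissible sphere tangent to $X$ at $p$ and minimal there. Locally it is the graph over $X$ of a function $k$ with $j^1k(p)=0$. Give it a tubular chart that agrees locally with $\Phi(x,k(x)+z)$. By Lemma~\ref{lem:control} (i), the operator $(v,a')\mapsto(Lv-a',j^1v(p'))$ on this sphere has a uniformly bounded right inverse for $p'$ near $p$, with $a'$ supported in a free disk. Cover $\supp H_0$ by finitely many such neighborhoods, each so small that $j^1k$ is small on it relative to the constants of its sphere.

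Assign to each $p_i$ its own copy of one of these spheres. Solve
\[
\cH(v_i)=\cH(0)+a_i'+f_i(y),\qquad j^1v_i(p_i)=\lambda_i(y)-j^1k_i(p_i),\qquad y_i=k_i+v_i.
\]
The coupling tends to zero in $C^1$, so the Implicit Function Theorem applies for small $d$. The resulting surface is a connected sum of $F$ with spheres, formed away from $K$. Its mean curvature is supported in small $C^1$ perturbations of compact sets on which the tangent planes lie in $\cO_0$. So it is admissible. Convergence near $K$ follows from elliptic regularity.
\end{proof}

\begin{proposition}\label{prop:global}
Every closed surface $X\colon F\to\Ss^3$ that is minimal near a compact set $K\subsetneq F$ is a smooth limit, near $K$, of admissible immersions of $F$ that are minimal near $K$ and have a free disk disjoint from $K$.
\end{proposition}

\begin{proof}
Let $U\subset\Ss^3$ be the open set of base points of planes in $\cO$.

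\emph{Every plane over $U$ lies in $\cO$.} Let $\Pi\in\cO$, and let $\Pi'\neq\Pi$ be a plane at the same point $x$. Take a catenoid with axis normal to $\Pi$ that is tangent to $\Pi'$ at $x$. By Remark~\ref{rem:local}, a large compact piece of it can be realized minimally at a small scale, keeping this tangent plane. Use cutoffs to join its two ends to two copies of an admissible sphere tangent to $\Pi$. The new mean curvature is supported where the tangent planes are close to $\Pi$, hence in $\cO$. Lemma~\ref{lem:transfer} shows that $\Pi'\in\cO$.

\emph{The conclusion holds if $X(\supp H)\subset U$ and $X(F\setminus K)$ meets $U$.} Join $X$ to an admissible sphere by a small tube in $U$, away from $K$. Then Lemma~\ref{lem:transfer} applies, with $H_1$ the mean curvature of that sphere. It also preserves the tangent plane at any chosen point of $K$. In particular, a sphere that meets $U$ and has $X(\supp H)\subset U$ is contained in $U$.

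It remains to show that $U=\Ss^3$. For large $n$, the chain $\Sigma_n$ is admissible and minimal, so it lies in $U$. Suppose $U\neq\Ss^3$, and let $x\notin U$ minimize the distance $\rho>0$ to $\Sigma_n$. Vary a minimizing geodesic from $\Sigma_n$ to $x$ by parallel fields. This gives a smooth function $\varphi\geq\operatorname{dist}(\cdot,\Sigma_n)$ near $x$, with $\varphi(x)=\rho$ and $\dd\varphi(x)\neq0$. Since $\Sigma_n$ is minimal, the trace of $\nabla^2\varphi$ on $\ker\dd\varphi(x)$ is minus the integral of $\Ric$ along the geodesic, and is therefore negative.

By Remark~\ref{rem:local}, there is a minimal disk tangent to $\ker\dd\varphi(x)$ on which $\varphi$ has a strict maximum at $x$: choose its second fundamental form to nearly cancel the trace-free part of $\nabla^2\varphi$. Complete a small such disk to a sphere in $\{\varphi<\rho\}\cup\{x\}$. This sphere is minimal near $x$ and lies in $U$ elsewhere. So $x\in U$, a contradiction.
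\end{proof}

\subsection{Closing up}
It remains to remove the mean curvature of an admissible surface. We do so with infinite cylinders, and then truncate them.

\begin{proof}[Proof of Theorem]
\emph{Preparation.} Modify $X$ away from $K$ so that it contains a small minimal disk outside $\overline{\mathcal N}$, and add this disk to $K$. By Proposition~\ref{prop:global}, we may assume that $X$ is admissible and has a free disk disjoint from $K$.

Pick a point of the added disk. By Lemma~\ref{lem:control} (i), a small perturbation with mean curvature in part of the free disk moves all other sheets off its image. So we may assume that $X$ has an exposed disk outside $\overline{\mathcal N}$. All later steps are $C^1$-small perturbations or attachments inside $\mathcal N$. Hence the final surfaces will be somewhere injective.

By interior estimates, the second fundamental forms over $D_*$ of the minimal cylinders of Section~\ref{subsec:switches} have a common bound. Using Remark~\ref{rem:local} and a $C^1$-small cutoff, insert in a free disk a tiny minimal disk $Z$ whose second fundamental form exceeds this bound. The surface is still admissible.

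\emph{A complete minimal surface.} Near $\supp H$, the surface is locally the graph of a function $k$ over $D_*$, with $|j^1k|<\eps_*/2$. Choose a tubular chart of $X$ that agrees there with the Fermi chart of $Y$, translated by $k$. By Lemma~\ref{lem:control} (ii), $L-\beta H$ is invertible if $\beta$ is a small nonzero multiple of the mean curvature. So Proposition~\ref{prop:many} applies with $H_0=H$, $E=\emptyset$ and $\mathcal A=0$.

Assign a copy of $Y$ to each $p_i$. In the chart of $Y$, the conditions of Proposition~\ref{prop:many} take the form \eqref{eq:digits}, with $j^1k(p_i)$ added to $\lambda_i$. For small $d$, Proposition~\ref{prop:digits} solves them with discrete controls. We obtain a complete minimal surface $\widehat X$, the connected sum of $F$ with finitely many cylinders. It converges smoothly to $X$ near $K$ and on $Z$ as $d\to0$. Fix $d$.

\emph{Its Jacobi fields.} The surface $\widehat X$ has bounded geometry and linear area growth. Its limits at infinity have no nonzero bounded Jacobi fields. The limit argument therefore gives
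\[
\|\phi\|\leq C\big(\|L\phi\|+\textstyle\sup_{K'}|\phi|\big)
\]
for some compact set $K'$. So the space of bounded Jacobi fields has finite dimension $l$. Applying the estimate to $\phi$ times truncated exponential weights of small rate shows that these fields decay exponentially.

By unique continuation, there are points $x_1,\dots,x_l\in Z$ and a basis $\phi_1,\dots,\phi_l$ with $\phi_i(x_j)=\delta_{ij}$. The tangent plane of $\widehat X$ at $x_j$ lies in $\cO_0$. Proposition~\ref{prop:digits}, with $N=1$ and $f_1=0$, provides a minimal cylinder $A_j$ tangent to $\widehat X$ at $x_j$. The tangency is simple, by the choice of $Z$. Let $e_j^+$ be the unit source on $\widehat X$ in \eqref{eq:tangent}.

\emph{Truncation.} By Remark~\ref{rem:truncate}, $A_j$ is a limit of minimal spheres $A_{j,n}$ with uniformly invertible Jacobi operators. Likewise, replace the cylinders of $\widehat X$ by the spheres of that remark, interpolating on a fixed annulus around each copy of $D_*$. This gives immersions $\widehat X_n$ of $F$ that converge locally to $\widehat X$. They have uniformly bounded geometry, and their mean curvature tends to zero.

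On $\widehat X$, the operator
\[
(u,b)\longmapsto\Big(Lu-\textstyle\sum_jb_je_j^+,\ \big(u(x_j)\big)_j\Big),\qquad b\in\R^l,
\]
is injective. Indeed, pairing with the $\phi_j$ gives $b=0$, and then $u=0$. By the limit argument and the Fredholm alternative, the same operator is uniformly invertible on $\widehat X_n$ for large $n$.

Let $\sigma_j^\pm$ be the sources of Proposition~\ref{prop:tangent} at $x_j$. Given $h\in\R^l$, consider the following system for $u$ on $\widehat X_n$, $u_j$ on $A_{j,n}$, and $b\in\R^l$:
\[
\cH(u)=\textstyle\sum_j(\sigma_j^++b_je_j^+),\qquad\cH(u_j)=\sigma_j^-,\qquad\text{the $j$th gap equals }h_j.
\]
At the tangent configuration, the derivative of the $j$th gap is $u(x_j)-u_j(x_j)$, and $D\sigma_j^\pm=0$. So, for small $h$ and large $n$, the system has a small solution that is continuous in $h$, with $\|u\|+\|u_j\|\leq C|h|+o_n(1)$. Here $o_n(1)\to0$ as $n\to\infty$, uniformly in $h$.

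Pair the first equation with $\phi_j$, cut off at a slowly diverging distance and transplanted to $\widehat X_n$. By the decay of $\phi_j$, the left side is $O(|h|^2)+o_n(1)$. On the faces $h_j=\pm r$ of the cube $[-r,r]^l$, we obtain from \eqref{eq:tangent} that
\[
b_j=\mp\frac{\pi r}{\log(1/r)}+o\Big(\frac r{\log(1/r)}\Big)+O(r^2)+o_n(1).
\]
The first term dominates if $r$ is small and then $n$ is large. By the Poincar\'e--Miranda theorem, $b=0$ at some $h$ in the cube. If $l=0$, there is nothing to solve for.

For this $h$, attach $A_{j,n}$ by a neck if $h_j\neq0$, and discard it if $h_j=0$. By Proposition~\ref{prop:tangent}, the result is a closed minimal surface. It is a connected sum of $F$ with spheres, formed away from $K$, so it is an immersion of $F$. Taking $d$ small, then $r$ small, and then $n$ large makes it as close to $X$ near $K$ as we wish.
\end{proof}

\begin{proof}[Proof of Corollary]
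By Remark~\ref{rem:local}, any plane is tangent to a small minimal disk. Extend the disk to an immersion of $F$ and apply the Theorem. Finitely many closed surfaces cannot be dense in a nonempty open set, so infinitely many distinct images meet it.
\end{proof}

\begin{remark}
The set $\mathcal U$ is open and dense, so it contains real analytic metrics and accumulates at the round metric and at every ellipsoid. The proof does not decide whether a given nonround ellipsoid belongs to $\mathcal U$. It also gives no bound on the area of the approximating surfaces.
\end{remark}

\begin{remark}
Positive Ricci curvature was used in three places: to find the intersecting spheres $S$ and $S'$, to make the necks of Lemma~\ref{lem:balanced} dense, and to prove $U=\Ss^3$ in Proposition~\ref{prop:global}. We do not know whether the Theorem holds for an open and dense set of all metrics on $\Ss^3$.
\end{remark}

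\begin{thebibliography}{99}

\bibitem{afl} A. Alarc\'on, F. Forstneri\v c, and F. J. L\'opez, \emph{Minimal surfaces from a complex analytic viewpoint}, Springer, 2021.

\bibitem{almgren} F. J. Almgren, \emph{Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem}, Ann. of Math. 84 (1966).

\bibitem{bp} R. G. Bettiol and P. Piccione, \emph{Bifurcations of Clifford tori in ellipsoids}, arXiv:2309.13758.

\bibitem{bd} C. Bonatti and L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996).

\bibitem{butscher-pacard} A. Butscher and F. Pacard, \emph{Doubling constant mean curvature tori in $S^3$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 5 (2006).

\bibitem{choi-schoen} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985).

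\bibitem{chu-li} A. C.-P. Chu and Y. Li, \emph{Existence of 5 minimal tori in 3-spheres of positive Ricci curvature}, arXiv:2409.09315.

\bibitem{clw} A. C.-P. Chu, Y. Li, and Z. Wang, \emph{An enumerative min-max theorem for minimal surfaces}, arXiv:2601.01736.

\bibitem{chu-stern} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.

\bibitem{frankel} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).

\bibitem{hitchin} N. J. Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere}, J. Differential Geom. 31 (1990).

\bibitem{hsiang-lawson} W.-Y. Hsiang and H. B. Lawson, \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. 5 (1971).

\bibitem{imn} K. Irie, F. C. Marques, and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018).

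\bibitem{km} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I}, Camb. J. Math. 11 (2023).

\bibitem{lawson} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).

\bibitem{li-wang} X. Li and Z. Wang, \emph{Existence of embedded minimal tori in three-spheres with positive Ricci curvature}, arXiv:2409.10391.

\bibitem{mn} F. C. Marques and A. Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. 161 (2012).

\bibitem{mns} F. C. Marques, A. Neves, and A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. 216 (2019).

\bibitem{mp} R. Mazzeo and F. Pacard, \emph{Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. 9 (2001).

\bibitem{newhouse} S. E. Newhouse, \emph{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES 50 (1979).

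\bibitem{otsuki} T. \^Otsuki, \emph{Minimal hypersurfaces in a Riemannian manifold of constant curvature}, Amer. J. Math. 92 (1970).

\bibitem{song} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023).

\bibitem{wang-zhou} Z. Wang and X. Zhou, \emph{Existence of four minimal spheres in $S^3$ with a bumpy metric}, arXiv:2305.08755.

\bibitem{white-tori} B. White, \emph{Every three-sphere of positive Ricci curvature contains a minimal embedded torus}, Bull. Amer. Math. Soc. 21 (1989).

\bibitem{white} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991).

\bibitem{planes} \emph{Density of tangent planes of closed minimal surfaces in three-manifolds}, preprint, arXiv:2612.46722.

\end{thebibliography}

\end{document}
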